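\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\uX}{\underline{X}}
\newcommand{\oX}{\overline{X}}
\newcommand{\uR}{\underline{R}}
\newcommand{\oR}{\overline{R}}

\title{The point of closest reach and the radial Wiener--Hopf factorisation\\ for all symmetric stable processes in $\mathbb{R}^d$}
\author{Claude}
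\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The classical formulas of Riesz and of Blumenthal, Getoor and Ray give the position at which an isotropic stable process first enters or leaves a ball. They underlie the known law of its point of closest reach to the origin, its radial Wiener--Hopf factorisation, and the explicit form of its Williams decomposition. We solve all of these problems for an arbitrary symmetric $\alpha$-stable process in $\R^d$, where $d\ge2$ and $0<\alpha<2$. The spectral measure may be singular. Without isotropy the radial part is in general not Markovian, and the Wiener--Hopf problem concerns non-commuting operators on the sphere. We show that it is solved by orthogonal polynomials. If $\psi$ is the characteristic exponent, the radial maximum is governed by the orthogonal polynomials of the weight $\psi$ on the sphere, and the radial minimum by those of the weight $1/\psi$. Among the consequences, the radial overshoot on leaving a ball does not depend on the spectral measure, and the distance of closest reach satisfies an elementary identity in law.

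\medskip
\noindent{\bf Key words:} Stable processes, self-similar Markov processes, Wiener--Hopf factorisation, path decompositions, orthogonal polynomials.

\noindent{\bf Mathematics Subject Classification:} 60G52, 60G18, 60J45, 31B15.
\end{abstract}

\section{Introduction}

This article develops an explicit radial fluctuation theory for stable processes which are not rotationally invariant.

Williams \cite{Williams} split a Brownian motion with drift at its minimum and identified the two pieces. Millar \cite{Millar} proved that such pieces are conditionally independent for very general Markov processes. Kyprianou, Motala and Rivero \cite{KMR} identified the pieces for a class of self-similar Markov processes in $\R^d$, split at the point of closest reach to the origin. Their description is in terms of a ladder potential of the Markov additive process (MAP) given by the Lamperti--Kiu transform. To use it, one must know that this potential has a density and one must compute it. This is a Wiener--Hopf problem for operators on the sphere.

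For stable processes the problem has been solved in two situations. In dimension one the operators are $2\times2$ matrices \cite{Deep1,Deep2}. For isotropic processes the operators commute, and Kyprianou, Rivero and Satitkanitkul \cite{Deep3} obtained the factorisation and the law of the point of closest reach from the first passage formulas of Riesz \cite{Riesz} and Blumenthal, Getoor and Ray \cite{BGR}. The associated conditioned processes are studied in \cite{KPS}. The isotropic theory uses inversion in spheres and the Markov property of the radial part. Neither is available for, say, a vector of independent Cauchy processes.

We solve the problem for every symmetric stable process $X$ in dimension $d\geq 2$. Here is the simplest consequence. Let $\psi$ be the characteristic exponent, and let $U$ be a random unit vector with density proportional to $1/\psi$. If $X$ starts at $x$, then
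\begin{equation}\label{intro}
\gamma_{1/2}\,\inf_{t\ge0}|X_t|^2\ \overset{\rm law}{=}\ \gamma_{(d-\alpha)/2}\,(x\cdot U)^2,
\end{equation}
where $\gamma_b$ is a standard gamma variable of shape $b$ and the factors on each side are independent. This is the degree zero case of a formula with one component for each orthogonal polynomial of the law of $U$. Together the components give the law of the point of closest reach. We also find the first entrance and exit laws of a ball, the law of the point of furthest reach, the factorisations at both radial extrema, and the ingredients of Williams' decomposition. By a linear change of variables the results apply to ellipsoids. To our knowledge they are new there even for the isotropic process.

Some exact results without isotropy were known. Ryznar \cite{Ryznar} computed the mean exit time from a ball for every symmetric stable process; see also \cite{KR} on harmonic functions in balls for rectilinear processes. Anisotropic Riesz potentials of certain densities on ellipsoids are written as integrals over the sphere in \cite{Frank,Mora}, by a Fourier method which has a precursor in contact mechanics \cite{Willis}. The marginal \eqref{intro} amounts to the equilibrium potential of a ball and is close to those formulas. Explicit solutions for the fractional Laplacian on ellipsoids are given in \cite{AJS}. Our calculations also draw on two classical ideas. One is the treatment of isotropic Riesz potentials by radial fractional integrals, one spherical harmonic at a time \cite{Rubin,DKK}. The other is Hobson's formula for the derivatives of a radial function \cite{Hobson}.

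The next section fixes the class of processes and introduces the objects that appear in the results.

\section{Main assumptions}

\subsection{Symmetric stable processes}

Let $\Sp$ be the unit sphere of $\R^d$, with uniform probability measure $\sigma$, and let $B_r=\{x:|x|<r\}$. Let $(X,\P_x)$ be a L\'evy process with filtration $(\mathcal F_t)$, shift operators $(\theta_t)$, and $\E_0[\e^{\iu\xi\cdot X_t}]=\e^{-t\psi(\xi)}$. The following is our only hypothesis, and it is in force throughout.

\begin{assumption}\label{ass}
We have $d\ge2$, $0<\alpha<2$ and
\[
\psi(\xi)=\int_{\Sp}|\xi\cdot v|^\alpha\mu(\dd v),
\]
where $\mu$ is a finite measure not carried by a proper linear subspace.
\end{assumption}

Thus $\psi$ is even, continuous, homogeneous of degree $\alpha$, and positive away from $0$. We put
\[
a=\alpha/2,\qquad \nu=(d-\alpha)/2,\qquad GF(x)=\E_x\int_0^\infty F(X_t)\,\dd t .
\]
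We use the following standard facts; see \cite{Sato}. For $t>0$, $X_t$ has a density bounded by $Ct^{-d/\alpha}$. Hence $G\one_K$ is bounded for compact $K$, and $|X_t|\to\infty$. On Schwartz functions, $G$ is the Fourier multiplier $1/\psi$ and the generator is $-\psi(D)$, with $\|\psi(D)\phi\|_\infty\le C\|\phi\|_{C^2}$.

\subsection{Radial extrema}

Write $\uR_t=\inf_{s\le t}|X_s|$ and $\oR_t=\sup_{s\le t}|X_s|$, and let
\[
T_r=\inf\{t\ge0:|X_t|<r\},\qquad \tau_r=\inf\{t\ge0:|X_t|\ge r\}.
\]
For $x\ne0$, scaling and symmetry show that $\P_x(|X_t|<|x|)$ and $\P_x(|X_t|>|x|)$ tend to $1/2$ as $t\downarrow0$. By Blumenthal's zero--one law,
\begin{equation}\label{regular}
\uR_t<|x|<\oR_t\quad\text{for all }t>0,\qquad \P_x\text{-a.s.}
\end{equation}
The second inequality also holds for $x=0$. By quasi-left continuity, for each fixed $r>0$,
\begin{equation}\label{qlc}
\tau_{r'}\uparrow\tau_r\quad\text{and}\quad X_{\tau_{r'}}\to X_{\tau_r}\quad\text{as }r'\uparrow r,\qquad\text{a.s.}
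\end{equation}

The points of closest and furthest reach up to time $t$ are
\[
\uX_t=\lim_{r\downarrow\uR_t}X_{T_r},\qquad \oX_t=\lim_{r\uparrow\oR_t}X_{\tau_r}.
\]
The limits exist because the passage times are monotone and the paths are c\`adl\`ag. They have norms $\uR_t$ and $\oR_t$. We define $\oX_{\tau_r-}$ in the same way from $\oR_{\tau_r-}$. The \emph{point of closest reach} and its time are
\[
X^*=\uX_\infty,\qquad g=\lim_{r\downarrow\uR_\infty}T_r .
\]
Theorem \ref{williams} shows that $X^*=X_g$ and that $g$ is the only time at which $|X|$ is minimal. The definitions give
\begin{equation}\label{shift}
\{s<g\}=\{\uR_\infty<\uR_s\},\qquad \uX_t=\uX_{t-s}\circ\theta_s\ \text{ on }\{\uR_t<\uR_s\},\quad s<t\le\infty .
\end{equation}
In particular $g>0$ a.s.\ when $x\neq0$.

\subsection{Orthogonal polynomials on the sphere}

Introduce three measures on $\Sp$ and a constant:
\[
\sigma_\pm(\dd v)=\psi(v)^{\pm1}\sigma(\dd v),\qquad \eta=\frac{\sigma_-}{\sigma_-(\Sp)},\qquad c=\frac{\Gamma(d/2)}{\Gamma(\nu)\,\sigma_-(\Sp)} .
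\]
Let $\cP_n$ be the space of real homogeneous polynomials of degree $n$ on $\R^d$, with $\cP_n=\{0\}$ for $n<0$. Set
\[
\cO_n^\pm=\{q\in\cP_n:\ \sigma_\pm(qp)=0\text{ for all }p\in\cP_{n-2}\}.
\]
Each of these spaces is computed by the Gram--Schmidt procedure from finitely many moments of $\sigma_\pm$. For either sign,
\begin{equation}\label{decomp}
\cP_n=\bigoplus_{0\le k\le n/2}|x|^{2k}\cO^\pm_{n-2k}.
\end{equation}
The spaces $\cO_n^\pm$, $n\ge0$, are mutually orthogonal in $L^2(\sigma_\pm)$. For degrees of equal parity this follows from the definition. For degrees of opposite parity it holds because $\psi$ is even. This is the essential use of symmetry, and we make no claim about asymmetric processes.

\subsection{Fractional integrals}

For a function $f$ on $[0,\infty)$ and $b>0$, let
\[
I^bf(\rho)=\frac1{\Gamma(b)}\int_0^\infty w^{b-1}f(\rho+w)\,\dd w,\qquad I^0f=f .
\]
The variable $\rho$ will always be a squared radius. For $q\in\cP_n$ define
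\begin{equation}\label{bracket}
[q,f](x)=\sum_{0\le k\le n/2}\frac{(-1)^k}{4^kk!}\,I^kf(|x|^2)\,\Delta^kq(x),\qquad x\in\R^d .
\end{equation}
Its value at $x$ depends only on the restriction of $f$ to $[|x|^2,\infty)$. Let $L^1_c$ denote the integrable functions on $[0,\infty)$ with compact support. Since $d\ge2$, the map $f\mapsto[q,f]$ is continuous from $L^1[0,R]$ to $L^1(\R^d)$ for every $R$.

For $0<r\le\infty$, let $\cD_r$ be the span of the functions $p(x)f(|x|^2)$, where $p$ is a polynomial and $f\in C_c^\infty[0,r^2)$. Every $\phi\in C_c^\infty(B_r)$ is a limit in $C^2$ of elements of $\cD_r$ with a common compact support: approximate $\phi$ by polynomials and multiply by a radial cut-off. The leading term of \eqref{bracket} is $q(x)f(|x|^2)$. So \eqref{decomp} and induction on the degree show that, for either sign,
\begin{equation}\label{span}
\cD_r=\operatorname{span}\{[q,f]:\ q\in\cO_n^\pm,\ n\ge0,\ f\in C_c^\infty[0,r^2)\}.
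\end{equation}

Finally, for $\rho<r^2$ put
\begin{align*}
P_rf(\rho)&=\frac{\sin\pi a}{\pi}\int_{r^2}^\infty\Big(\frac{r^2-\rho}{w-r^2}\Big)^a\frac{f(w)}{w-\rho}\,\dd w,\\
Q_rf(\rho)&=f(\rho)+\frac{\sin\pi a}{\pi}\int_{r^2}^\infty\Big(\frac{w-r^2}{r^2-\rho}\Big)^a\frac{f(w)}{w-\rho}\,\dd w,
\end{align*}
and let $P_rf=f$ and $Q_rf=0$ on $[r^2,\infty)$. The kernels are the overshoot densities of an $a$-stable subordinator and of its negative. In particular $Q_r$ is a contraction of $L^1$. Neither operator depends on $d$ or $\mu$.

\section{Main results}

We begin with the extension of the formulas of Riesz and of Blumenthal, Getoor and Ray.

\begin{theorem}[First exit and first entrance]\label{passage}
Let $r>0$ and $n\ge0$.
\begin{itemize}
\item[(i)] If $q\in\cO_n^+$ and $f$ is bounded and measurable with compact support, then
\[
\E_x\big[[q,f](X_{\tau_r})\big]=[q,P_rf](x),\qquad x\in\R^d .
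\]
\item[(ii)] If $q\in\cO_n^-$ and $f\in L^1_c$, then
\[
\int_{\R^d}[q,f](x)\,\P_x(X_{T_r}\in\dd y,\ T_r<\infty)\,\dd x=[q,Q_rf](y)\,\dd y .
\]
\end{itemize}
\end{theorem}

By \eqref{span}, these identities determine both laws. For example, for any polynomial $p$ they express $\E_x[p(X_{\tau_r})f(|X_{\tau_r}|^2)]$ as a finite sum of explicit radial integrals. The case $q=1$ contains two universality statements. From every starting point, the law of $|X_{\tau_r}|$ is the same as for the isotropic process. From a rotationally invariant initial density, the whole law of $X_{T_r}$ is the same as for the isotropic process.

Our central result is the following.

\begin{theorem}[Radial Wiener--Hopf factorisation]\label{WH}
There are measurable functions $u^\pm\ge0$ on $\R^d\times\R^d$, with $u^-(x,y)=0$ unless $|y|<|x|$ and $u^+(x,y)=0$ unless $|y|>|x|$, which have the following properties.
\begin{itemize}
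\item[(i)] They are determined almost everywhere by the relations, valid for $f\in C_c^\infty[0,\infty)$ and $n\geq 0$,
\begin{align}
\int[q,f](x)\,u^-(x,y)\,\dd x&=q(y)\,I^af(|y|^2),&& q\in\cO_n^-,\ \text{a.e. }y,\label{uminus}\\
\int u^+(x,y)\,q(y)f(|y|^2)\,\dd y&=[q,I^af](x),&& q\in\cO_n^+,\ x\in\R^d.\label{uplus}
\end{align}
\item[(ii)] The points of closest and furthest reach have the laws
\begin{align}
\P_x(X^*\in\dd y)&=c\,\frac{u^-(x,y)}{\psi(y)}\,\dd y,&& x\ne0,\label{closest}\\
\P_x(\oX_{\tau_r-}\in\dd y)&=\frac{u^+(x,y)}{\Gamma(1-a)(r^2-|y|^2)^a}\one_{B_r}(y)\,\dd y,&& |x|<r.\label{furthest}
\end{align}
\item[(iii)] For every $x\ne0$,
\begin{align}
\int_0^\infty\P_x(\uX_t\in\dd y,\ X_t\in\dd z)\,\dd t&=\frac{u^-(x,y)\,u^-(z,y)}{2^\alpha\psi(y)}\,\dd y\,\dd z,\label{WHmin}\\
\int_0^\infty\P_x(\oX_t\in\dd y,\ X_t\in\dd z)\,\dd t&=\frac{u^+(x,y)\,u^+(z,y)}{2^\alpha\psi(y)}\,\dd y\,\dd z.\label{WHmax}
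\end{align}
\end{itemize}
\end{theorem}

Note that $\psi$, a function of the Fourier variable, is evaluated here at a point of physical space. In the language of \cite{KMR,Deep3}, $u^-$ and $u^+$ play the role of the densities of the descending and ascending ladder potentials of the underlying MAP. Integrating over $y$ in (iii) gives two factorisations of $G$, each of which extends the factorisation of \cite{Deep3}. In the isotropic case one kernel serves for both. In general they come from different families of polynomials.

Integrating only over $|y|>r$ in \eqref{WHmin}, or $|y|<r$ in \eqref{WHmax}, gives the Green function of the exterior or the interior of $B_r$. By the compensation formula, multiplying instead by the L\'evy measure gives the joint law of the previous extremum and the two ends of a jump across the sphere at first passage.

For the point of closest reach, the relation \eqref{uminus} can be inverted in closed form. Let $\Pi_n$ be the orthogonal projection of $L^2(\eta)$ onto $\cO_n^-$. Let $Z_l$ be the reproducing kernel in $L^2(\sigma)$ of the spherical harmonics of degree $l$. Write
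\[
J_{n,k}(\rho)={}_2F_1(-k,\ k+n+d/2-1;\ a;\ 1-\rho),
\]
which is a Jacobi polynomial of degree $k$.

\begin{theorem}[Point of closest reach]\label{pocr}
\leavevmode
\begin{itemize}
\item[(i)] Let $x\ne0$ and $q\in\cO_n^-$. Let $j\ge0$ be real and put $N=n+2j$. Then
\begin{equation}\label{moments}
\E_x\big[|X^*|^{2j}q(X^*)\big]=\frac{2^N\Gamma(j+1)\Gamma(n+j+\nu)}{\Gamma(\nu)\Gamma(N+1)}\int_\Sp|x\cdot v|^N\operatorname{sgn}(x\cdot v)^n\,q(v)\,\eta(\dd v).
\end{equation}
In particular \eqref{intro} holds.
\item[(ii)] For almost every $(x,\rho,v)\in\Sp\times(0,1)\times\Sp$,
\[
u^-(x,\sqrt\rho\,v)=\frac{\Gamma(d/2)}{\pi^{d/2}\Gamma(a)}(1-\rho)^{a-1}\lim_{\zeta\uparrow1}\sum_{l\ge0}\zeta^l\sum_{n+2k=l}\rho^{n/2}J_{n,k}(\rho)\,\big(\Pi_nZ_l(x,\cdot)\big)(v).
\]
\end{itemize}
\end{theorem}

Other starting radii in (ii) follow by scaling. By \eqref{decomp}, part (i) gives every moment of the bounded vector $X^*$. For instance,
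\begin{equation}\label{mean}
\E_x[X^*]=(d-\alpha)\int_\Sp(x\cdot v)\,v\,\eta(\dd v).
\end{equation}
The case $n=0$ also solves an inverse problem. The laws of $|X^*|$ under $\P_x$, $x\in\Sp$, determine the even moments of the even measure $\eta$. They therefore determine $X$ up to a linear change of time.

The last theorem gives the path decomposition.

\begin{theorem}[Williams' decomposition]\label{williams}
Let $x\ne0$. Under $\P_x$, almost surely, $g$ is the only time at which $|X|$ attains its infimum, and $X_{g-}=X_g=X^*$. Given $X^*$, the paths $(X_t,\,t<g)$ and $(X_{g+t},\,t\ge0)$ are independent. Their conditional laws are determined by
\begin{align}
\P_x(A,\ s<g\mid X^*=y)&=\E_x\Big[\one_A\one_{\{s<T_{|y|}\}}\frac{u^-(X_s,y)}{u^-(x,y)}\Big],\label{pre}\\
\E_x\Big[\int_g^\infty\Psi\circ\theta_t\,\dd t\ \Big|\ X^*=y\Big]&=\frac1{2^\alpha c}\int u^-(z,y)\,\E_z[\Psi;\ T_{|y|}=\infty]\,\dd z .\label{post}
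\end{align}
Here $s>0$, $A\in\mathcal F_s$, $\Psi\ge0$ is a measurable path functional, and each identity holds for almost every $y$ with respect to the law of $X^*$.
\end{theorem}

So the first piece is the Doob transform of the killed process by $u^-(\cdot,y)$. The second is the process conditioned to avoid $B_{|y|}$, with its entrance from $y$ described by the same function. The general theorem of \cite{KMR} assumes that the ladder potential has a continuous density. We do not assert continuity, and we prove Theorem \ref{williams} directly.

The remainder is arranged as follows. Section \ref{calc} proves two Plancherel identities and deduces Theorem \ref{passage}. Section \ref{proofWH} proves Theorem \ref{WH} by observing $X$ as it crosses a fine grid of spheres. Section \ref{proofrest} proves Theorems \ref{pocr} and \ref{williams}. Sections \ref{iso} and \ref{cauchy} treat examples. No isotropic fluctuation identity is used in the proofs.

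\section{Calculations with orthogonal polynomials}\label{calc}

We write $\langle\cdot,\cdot\rangle$ for the pairing with respect to Lebesgue measure on $\R^d$. \emph{When a function of one variable appears in an integral over $y\in\R^d$, or multiplies a polynomial in $y$, it is evaluated at $|y|^2$.}

\subsection{Two Plancherel identities}

Let $\cS$ be the space of restrictions of Schwartz functions to $[0,\infty)$, and let $e_\lambda(\rho)=\e^{-\lambda\rho}$. The functions $e_\lambda$, $\lambda>0$, span a dense subspace of $\cS$. This follows from the Hahn--Banach theorem, since a tempered distribution on the half-line is determined by its Laplace transform.

On $\cS$ the operator $I^a$ has the inverse $I^{-a}f=-I^{1-a}(f')$. All the operators $I^b$ just defined are continuous on $\cS$, preserve $C_c^\infty[0,r^2)$, and satisfy $I^be_\lambda=\lambda^{-b}e_\lambda$. The map $f\mapsto[q,f]$ is continuous from $\cS$ to the Schwartz space of $\R^d$.

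For $q\in\cP_n$ we have the following case of Hobson's formula:
\[
[q,e_\lambda](x)=(-2\lambda)^{-n}q(\partial)\,\e^{-\lambda|x|^2}.
\]
Indeed, for $q(x)=(x\cdot v)^n$ this is Rodrigues' formula for the Hermite polynomials, and such $q$ span $\cP_n$. Consequently
\begin{equation}\label{FT}
\int\e^{\iu\xi\cdot x}[q,e_\lambda](x)\,\dd x=\Big(\frac\pi\lambda\Big)^{d/2}\Big(\frac{\iu}{2\lambda}\Big)^nq(\xi)\,\e^{-|\xi|^2/4\lambda}.
\end{equation}

The next proposition is the key step. It turns the non-local operators $G$ and $\psi(D)$ into multiplication operators, by transformations which preserve the property of being supported in a centred ball.

\begin{proposition}\label{planch}
Let $h\in\cS$, and let $f$ belong to $\cS$ or to $L^1_c$. Then
\begin{align}
\big\langle[q,f],G[p,h]\big\rangle&=2^{-\alpha}\int (I^af)(I^ah)\,\frac{qp}{\psi}\,\dd y,&& q\in\cO_n^-,\ p\in\cO_l^-,\label{Pminus}\\
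\big\langle[q,I^af],\psi(D)[p,h]\big\rangle&=2^{\alpha}\int f\,(I^{-a}h)\,qp\,\psi\,\dd y,&& q\in\cO_n^+,\ p\in\cO_l^+.\label{Pplus}
\end{align}
\end{proposition}

\begin{proof}
For $f=e_\lambda$ and $h=e_{\lambda'}$, the two claims read
\[
\big\langle[q,e_\lambda],\psi(D)^{\pm1}[p,e_{\lambda'}]\big\rangle=(4\lambda\lambda')^{\pm a}\int qp\,\psi^{\pm1}\e^{-(\lambda+\lambda')|y|^2}\dd y .
\]
Apply Parseval's identity and \eqref{FT} on the left. In polar coordinates both sides contain the factor $\sigma_\pm(qp)$, so both vanish if $l\ne n$. If $l=n$, the left side is
\[
(4\lambda\lambda')^{-n-d/2}\int q(\xi)p(\xi)\psi(\xi)^{\pm1}\exp\Big(-\frac{\lambda+\lambda'}{4\lambda\lambda'}|\xi|^2\Big)\dd\xi .
\]
The substitution $\xi=2\sqrt{\lambda\lambda'}\,y$ gives the right side.

By continuity and density, the identities hold for $f,h\in\cS$. For fixed $h$, both sides are also continuous in $f\in L^1[0,R]$. On the left this is because $G[p,h]$ and $\psi(D)[p,h]$ are bounded. On the right it is clear for \eqref{Pplus}. For \eqref{Pminus} it follows from
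\[
\int_0^\infty I^a|f|(\rho)\,\rho^{\nu-1}\dd\rho=\frac{\Gamma(\nu)}{\Gamma(d/2)}\int_0^\infty|f(\rho)|\,\rho^{d/2-1}\dd\rho.\qedhere
\]
\end{proof}

We need a companion identity for homogeneous functions. For $q\in\cO_n^\pm$, $j\ge0$ and $N=n+2j$, put
\[
K_j^\pm q(x)=\frac{2^N\Gamma(j+1)\Gamma(n+j+d/2\pm a)}{\Gamma(d/2)\Gamma(N+1)}\int_\Sp|x\cdot v|^N\operatorname{sgn}(x\cdot v)^nq(v)\,\sigma_\pm(\dd v).
\]
Then $K_0^-1=1/c$, and the right side of \eqref{moments} is $cK_j^-q(x)$.

\begin{lemma}\label{ridge}
For $q\in\cO_n^\pm$, $p\in\cO_l^\pm$ and $h\in\cS$,
\begin{equation}\label{K}
\big\langle K_j^\pm q,[p,h]\big\rangle=\int|y|^{2j}\,(I^{\mp a}h)\,qp\,\psi^{\pm1}\dd y .
\end{equation}
For either sign, the functions $K_j^\pm q$ with integer $j$ span all polynomials.
\end{lemma}

\begin{proof}
It suffices to take $h=e_\lambda$. By \eqref{FT}, for $v\in\Sp$ the image of $[p,e_\lambda](x)\dd x$ under $x\mapsto x\cdot v$ is
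\[
p(v)\,(\pi/\lambda)^{(d-1)/2}(-2\lambda)^{-l}\,\partial_w^l\e^{-\lambda w^2}\,\dd w .
\]
Hence both sides of \eqref{K} contain the factor $\sigma_\pm(qp)$, and we may assume $l=n$. Integrating by parts $n$ times and using the duplication formula, we obtain
\[
\int|x\cdot v|^N\operatorname{sgn}(x\cdot v)^n[p,e_\lambda](x)\,\dd x=p(v)\,\frac{\pi^{d/2}\Gamma(N+1)}{2^N\Gamma(j+1)}\,\lambda^{-n-j-d/2}.
\]
So the left side of \eqref{K} is
\[
\sigma_\pm(qp)\,\frac{\pi^{d/2}\Gamma(n+j+d/2\pm a)}{\Gamma(d/2)}\,\lambda^{-n-j-d/2}.
\]
Polar coordinates give the same value for the right side.

For integer $N$, the map $p\mapsto\int(x\cdot v)^Np(v)\sigma_\pm(\dd v)$ from $\cP_N$ to itself is injective, because the functions $v\mapsto(x\cdot v)^N$ span $\cP_N$. It is therefore onto. The last claim now follows from \eqref{decomp}.
\end{proof}

\subsection{Proof of Theorem \ref{passage}}

Euler's beta integral gives
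\[
\frac{\sin\pi a}{\pi}\int_0^{b_2}\Big(\frac{b_1}{w}\Big)^a\frac{(b_2-w)^{a-1}}{b_1+w}\,\dd w=(b_1+b_2)^{a-1},\qquad b_1,b_2>0 .
\]
By Fubini's theorem it follows that
\begin{equation}\label{PQ}
P_rI^ak=I^ak\quad\text{if $k=0$ on }[0,r^2),\qquad\qquad I^aQ_rf=\one_{[0,r^2)}I^af\quad\text{a.e.}
\end{equation}
Here $k$ is bounded with compact support and $f\in L^1_c$.

\begin{lemma}\label{dirichlet}
Let $q\in\cO_n^+$, $\beta\in\R$ and $j\ge0$. Let $k$ be bounded and measurable with compact support, and suppose $k(\rho)=\beta\rho^j$ for $\rho<r^2$. Then $V=[q,I^ak]$ satisfies
\[
V(x)=\E_x[V(X_{\tau_r})]+2^\alpha\beta\,\E_x\int_0^{\tau_r}K_j^+q(X_t)\,\dd t,\qquad x\in\R^d .
\]
\end{lemma}

\begin{proof}
The function $V$ is continuous with compact support. Put $F=2^\alpha\beta K_j^+q$. If $h\in C_c^\infty[0,r^2)$, then $I^{-a}h$ vanishes on $[r^2,\infty)$. So \eqref{Pplus}, \eqref{K} and \eqref{span} give
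\[
\langle V,\psi(D)\phi\rangle=\langle F,\phi\rangle
\]
for $\phi\in\cD_r$. By approximation this holds for all $\phi\in C_c^\infty(B_r)$.

Let $\chi_\delta$ be a smooth mollifier supported in $B_\delta$. Then $\psi(D)(V*\chi_\delta)=F*\chi_\delta$ on $B_{r-\delta}$. For $r'<r-\delta$, Dynkin's formula yields
\[
V*\chi_\delta(x)=\E_x[V*\chi_\delta(X_{\tau_{r'}})]+\E_x\int_0^{\tau_{r'}}F*\chi_\delta(X_t)\,\dd t .
\]
Let $\delta\downarrow0$ and then $r'\uparrow r$, using \eqref{qlc} and $\E_x\tau_r<\infty$.
\end{proof}

\noindent\emph{Proof of (i).} Let $f\in C_c^\infty[0,\infty)$ and $k=\one_{[r^2,\infty)}I^{-a}f$. Then $I^ak=f$ on $[r^2,\infty)$, so $I^ak=P_rf$ by \eqref{PQ}. Moreover $[q,P_rf]=[q,f]$ outside $B_r$. Lemma \ref{dirichlet} with $\beta=0$ now gives the claim. For fixed $x$, both sides are integrals of $f$ against signed Radon measures. The identity therefore extends to bounded measurable $f$ with compact support.

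\medskip
\noindent\emph{Proof of (ii).} Let $\kappa$ be the left side minus the right side. It is a finite signed measure on $\overline{B_r}$. Take $\phi=[p,h]$ with $p\in\cO_l^-$ and $h\in C_c^\infty[0,r^2)$. Since $\phi$ vanishes outside $B_r$, the strong Markov property gives $G\phi(x)=\E_x[G\phi(X_{T_r});T_r<\infty]$. By \eqref{Pminus} and \eqref{PQ},
\[
\kappa(G\phi)=\big\langle[q,f-Q_rf],G[p,h]\big\rangle=2^{-\alpha}\int_{|y|\ge r}(I^af)(I^ah)\frac{qp}\psi\,\dd y=0 .
\]
The functional $\phi\mapsto\kappa(G\phi)$ is a finite signed measure on $B_r$. By \eqref{span}, it vanishes on every bounded measurable $\phi$ which is zero outside $B_r$.

It remains to deduce that $\kappa=0$, which we do by a standard sweeping argument. Let $F\in C_c^\infty(\R^d)$, and put
\[
L_t=\int_0^t\one_{B_r}(X_s)\,\dd s,\qquad \phi_m(x)=m\one_{B_r}(x)\,\E_x\int_0^\infty\e^{-mL_t}F(X_t)\,\dd t .
\]
The Markov property and Fubini's theorem give
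\[
G\phi_m(x)=\E_x\int_0^\infty(1-\e^{-mL_t})F(X_t)\,\dd t .
\]
For $x\in\overline{B_r}$, right continuity and \eqref{regular} show that $L_t>0$ for all $t>0$. So $G\phi_m\to GF$ boundedly on $\overline{B_r}$, and $\kappa(GF)=0$. Applying this to all translates of $F$ gives $\hat\kappa(-\xi)\hat F(\xi)/\psi(\xi)=0$ a.e. Since $F$ is arbitrary, $\kappa=0$. \hfill$\square$

\section{Proof of Theorem \ref{WH}}\label{proofWH}

In this section $\varepsilon\in(0,1)$ tends to zero along a sequence. That \eqref{uminus} and \eqref{uplus} determine $u^\pm$ almost everywhere follows from \eqref{span}, \eqref{decomp} and the density of $\cD_\infty$.

\subsection{The radial maximum}

Fix $x\in\R^d$. For $i\ge0$ put $\rho_i=|x|^2+i\varepsilon$, $t_i=\tau_{\sqrt{\rho_i}}$ and $Y_i=X_{t_i}$. Define a positive measure by
\[
M_\varepsilon(\phi)=\sum_{i\ge0}\E_x[\phi(Y_i)\,\ell_i(Y_i)],\qquad \ell_i(y)=\frac{(\rho_{i+1}-|y|^2)_+^a}{\Gamma(1+a)} .
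\]

\emph{Step 1: convergence of $M_\varepsilon$.} Let $q\in\cO_n^+$, $f\in C_c^\infty[0,\infty)$ and $f_i=I^a(f\one_{[\rho_i,\rho_{i+1})})$. Lemma \ref{dirichlet} with $\beta=0$ gives
\begin{equation}\label{summax}
\sum_i\E_x\big[[q,f_i](Y_i)\big]=\sum_i[q,f_i](x)=[q,I^af](x).
\end{equation}
Take first $q=1$ and $f\ge0$ with $f=1$ on $[0,R^2+1]$. This shows that $M_\varepsilon(B_R)\le I^af(|x|^2)$, so the measures $M_\varepsilon$ are locally uniformly bounded. For general $q$ and $f$, the definition \eqref{bracket} gives
\[
[q,f_i](y)=\ell_i(y)\big(q(y)f(|y|^2)+O(\varepsilon)\big),\qquad |y|^2\ge\rho_i .
\]
The error is uniform and vanishes outside a fixed ball. Hence $M_\varepsilon(qf)\to[q,I^af](x)$ by \eqref{summax}. The functions $qf$ span $\cD_\infty$, so $M_\varepsilon$ converges vaguely to a positive measure $M(x,\cdot)$ with
\begin{equation}\label{M}
M(x,qf)=[q,I^af](x).
\end{equation}
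This formula shows that $M$ is a measurable kernel. The case $q=1$ shows that the image of $M(x,\cdot)$ under $y\mapsto|y|^2$ has density $(\rho-|x|^2)^{a-1}/\Gamma(a)$ on $(|x|^2,\infty)$.

\smallskip
\emph{Step 2: the point of furthest reach.} Let $|x|<r$, and let $i^*$ be the index with $t_{i^*}<\tau_r\le t_{i^*+1}$. Then $\rho_{i^*}\le\oR_{\tau_r-}^2\le\rho_{i^*+1}$. It follows that $Y_{i^*}\to\oX_{\tau_r-}$ a.s.; possible equality at the lower grid point is covered by \eqref{qlc}.

When $\rho_{i+1}<r^2$, we have $i^*=i$ exactly when $|Y_i|^2<\rho_{i+1}$ and $|Y_{i+1}|\ge r$. By Theorem \ref{passage}(i) with $q=1$, the probability of this event given $Y_i=y$ is
\[
\frac{\sin\pi a}\pi\int_{r^2}^\infty\frac{(\rho_{i+1}-|y|^2)_+^a}{(w-\rho_{i+1})^a}\frac{\dd w}{w-|y|^2}=\ell_i(y)\Big(\frac{(r^2-|y|^2)^{-a}}{\Gamma(1-a)}+o(1)\Big),
\]
uniformly on compact subsets of $B_r$. Therefore
\begin{equation}\label{furthestM}
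\E_x[\phi(\oX_{\tau_r-})]=\int_{B_r}\frac{\phi(y)\,M(x,\dd y)}{\Gamma(1-a)(r^2-|y|^2)^a},\qquad\phi\in C_c(B_r).
\end{equation}
By Step 1 the measure on the right has mass one. It is thus the whole law of $\oX_{\tau_r-}$.

\smallskip
\emph{Step 3: absolute continuity.} Use \eqref{K} with $h=I^af$, together with \eqref{M}. This gives the identity of signed Radon measures
\begin{equation}\label{adjoint}
\int K_j^+q(z)\,M(z,\dd y)\,\dd z=|y|^{2j}q(y)\psi(y)\,\dd y,\qquad q\in\cO_n^+ .
\end{equation}
Let $E$ be a Lebesgue-null Borel set. Since $K_0^+1$ is a positive constant, $M(z,E)=0$ for a.e.\ $z$. On the event $\{s<\tau_r,\ \oR_s<\oR_{\tau_r-}\}$, the point $\oX_{\tau_r-}$ is unchanged by the shift $\theta_s$. By \eqref{regular}, the $\P_x$-probability of this event tends to one as $s\downarrow0$. Since $X_s$ has a density, the Markov property and \eqref{furthestM} give $\P_x(\oX_{\tau_r-}\in E)=0$ for every $x\in B_r$.

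Hence $M(x,\cdot)$ is absolutely continuous for every $x$. Let $u^+$ be a jointly measurable density. Then \eqref{M} and \eqref{furthestM} are \eqref{uplus} and \eqref{furthest}.

\smallskip
\emph{Step 4: the factorisation.} Let $F=K_j^+q$ with $j$ an integer. Apply Lemma \ref{dirichlet} with $r^2=\rho_{i+1}$ and $k(\rho)=\rho^j\one_{[0,\rho_{i+1})}(\rho)$. For $|y|^2\ge\rho_i$ we get, locally uniformly,
\[
\E_y\int_0^{t_{i+1}}F(X_t)\,\dd t=2^{-\alpha}[q,I^ak](y)=2^{-\alpha}\ell_i(y)\big(|y|^{2j}q(y)+O(\varepsilon)\big).
\]
Put $Y_t^\varepsilon=Y_i$ for $t_i\le t<t_{i+1}$. As in Step 2, $Y_t^\varepsilon\to\oX_t$. Let $\phi\in C_c(\R^d)$. There is an $R$, independent of $\varepsilon$, such that $\phi(Y^\varepsilon_t)=0$ for $t\geq\tau_R$. Dominated convergence, the strong Markov property and Step 1 now give
\[
\E_x\int_0^\infty\phi(\oX_t)F(X_t)\,\dd t=\lim_{\varepsilon\to0}\E_x\int_0^\infty\phi(Y^\varepsilon_t)F(X_t)\,\dd t=2^{-\alpha}\int u^+(x,y)\phi(y)|y|^{2j}q(y)\,\dd y .
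\]
By \eqref{adjoint}, $|y|^{2j}q(y)=\psi(y)^{-1}\int F(z)u^+(z,y)\dd z$ for a.e.\ $y$. By Lemma \ref{ridge}, the two sides of \eqref{WHmax} therefore agree on $\phi(y)F(z)$ for every polynomial $F$. Both are carried by $\{|z|\le|y|\}$, so they are equal.

\subsection{The radial minimum}

Here we need the behaviour of the escape probability and of the Green potential just outside a sphere. Averages over thin shells will suffice, so no boundary regularity theory is required. We treat the two functions together. Let $(V_r,W)$, $r\ge0$, be one of the pairs
\begin{itemize}
\item[(a)] $V_r(y)=\P_y(T_r=\infty)$ and $W=c$;
\item[(b)] $V_r(y)=\E_y\int_0^{T_r}[\tilde q,h](X_t)\,\dd t$ and $W=2^{-\alpha}\tilde q\,I^ah$, where $\tilde q\in\bigcup_n\cO_n^-$ and $h\in C_c^\infty[0,\infty)$.
\end{itemize}
In both cases $V_r=0$ on $B_r$, and
\begin{equation}\label{flux}
\big\langle[p,k],V_r\big\rangle=\int_{|y|>r}(I^ak)\,\frac{pW}{\psi}\,\dd y,\qquad p\in\cO_l^-,\ k\in L^1_c .
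\end{equation}
Indeed, for $r=0$, case (b) is \eqref{Pminus}. Case (a) is \eqref{K} with $K_0^-1=1/c$, extended to $L^1_c$ as in Proposition \ref{planch}. For $r>0$ we have $V_r(y)=V_0(y)-\E_y[V_0(X_{T_r});T_r<\infty]$. By Theorem \ref{passage}(ii), the left side of \eqref{flux} is then $\langle[p,k-Q_rk],V_0\rangle$, and \eqref{PQ} applies.

\begin{lemma}\label{shell}
Let $S=\{y:r^2\le|y|^2<r^2+\varepsilon\}$ and
\[
k(\rho)=\frac{(r^2+\varepsilon-\rho)^{-a}}{\Gamma(1-a)}\one_{[r^2,r^2+\varepsilon)}(\rho).
\]
For continuous $\Phi$ on $\R^d$, uniformly for $r$ in compact subsets of $(0,\infty)$,
\[
\int_Sk\,|V_r|\,\dd y=O(\varepsilon),\qquad \int_Sk\,\Phi V_r\,\dd y=\int_S\frac{\Phi W}{\psi}\,\dd y+o(\varepsilon).
\]
\end{lemma}

\begin{proof}
On $[r^2,r^2+\varepsilon)$ we have $I^ak=1$, and $0\le I^mk\le C_m\varepsilon k$ for integers $m\ge1$. All these functions vanish beyond $r^2+\varepsilon$. So \eqref{flux} gives, for $p\in\cO_l^-$,
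\begin{equation}\label{shell1}
\Big|\int_Sk\,pV_r\,\dd y-\int_S\frac{pW}\psi\,\dd y\Big|\le C_p\,\varepsilon\int_Sk\,|V_r|\,\dd y ,
\end{equation}
and the left side is zero when $p=1$. As $S$ has volume $O(\varepsilon)$, the first estimate follows whenever $V_r\ge0$. In case (b), $|V_r|$ is bounded by the function of the same kind built from a smooth, compactly supported radial majorant of $|[\tilde q,h]|$. The first estimate therefore always holds.

By \eqref{shell1}, the second estimate holds for $\Phi=p$. Since $|y|^{2m}=r^{2m}+O(\varepsilon)$ on $S$, it holds for all polynomials by \eqref{decomp}. The first estimate and Weierstrass' theorem extend it to continuous $\Phi$.
\end{proof}

Put $r_i=\sqrt{i\varepsilon}$. Let $q\in\cO_n^-$, $f\in C_c^\infty[0,\infty)$ and $\phi\in C_c(\R^d\setminus\{0\})$. We claim that, locally uniformly,
\begin{equation}\label{edge}
[q,Q_{r_i}f](y)=\frac{(r_i^2-|y|^2)^{-a}}{\Gamma(1-a)}\Big(q(y)I^af(|y|^2)+O(\varepsilon^a)\Big),\qquad r_{i-1}\le|y|<r_i .
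\end{equation}
The functions $f$ and $I^mQ_{r_i}f$, $m\ge1$, are bounded, because $Q_{r_i}$ is a contraction of $L^1$. The corresponding terms are absorbed in the error. For the remaining term, put $\delta=r_i^2-|y|^2\le\varepsilon$. Then
\[
\Big|\int_0^\infty\frac{w^af(r_i^2+w)}{w+\delta}\,\dd w-\Gamma(a)I^af(r_i^2)\Big|\le\|f\|_\infty\int_0^\infty\frac{\delta w^{a-1}}{w+\delta}\,\dd w=O(\delta^a).
\]
Since $I^af$ is smooth and $\Gamma(a)\sin(\pi a)/\pi=1/\Gamma(1-a)$, this proves \eqref{edge}.

Theorem \ref{passage}(ii) gives
\[
\int[q,f](x)\sum_{i\ge1}\E_x\big[(\phi V_{r_{i-1}})(X_{T_{r_i}});\,T_{r_i}<\infty\big]\dd x=\sum_{i\ge1}\int[q,Q_{r_i}f]\,\phi\,V_{r_{i-1}}\,\dd y .
\]
The $i$th integrand on the right is supported in the shell $r_{i-1}\le|y|<r_i$. Only $O(1/\varepsilon)$ shells meet the support of $\phi$. By \eqref{edge} and Lemma \ref{shell}, the right side converges to
\[
\int\phi\,(I^af)\,\frac{qW}{\psi}\,\dd y .
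\]
To identify the left side, set $Y_t^\varepsilon=X_{T_{r_i}}$ on $\{r_{i-1}\le\uR_t<r_i\}$, for $t\le\infty$. By definition $Y_t^\varepsilon\to\uX_t$. By the strong Markov property, the sum on the left is $\E_x[\phi(Y^\varepsilon_\infty)]$ in case (a), and $\E_x\int_0^\infty\phi(Y_t^\varepsilon)[\tilde q,h](X_t)\dd t$ in case (b). Dominated convergence yields
\begin{align}
\int[q,f](x)\,\E_x[\phi(X^*)]\,\dd x&=c\int\phi\,(I^af)\,\frac{q}{\psi}\,\dd y,\label{limA}\\
\int[q,f](x)\,\E_x\Big[\int_0^\infty\phi(\uX_t)[\tilde q,h](X_t)\,\dd t\Big]\dd x&=2^{-\alpha}\int\phi\,(I^af)(I^ah)\,\frac{q\tilde q}{\psi}\,\dd y.\label{limB}
\end{align}

Take $q=1$ and $f\ge0$ in \eqref{limA}. By \eqref{flux} with $r=0$, the measure on the right has mass $\int f(|x|^2)\dd x$. Hence $\P_x(X^*=0)=0$ for a.e.\ $x$. It also follows that, for each Lebesgue-null Borel set $E$, we have $\P_x(X^*\in E)=0$ for a.e.\ $x$. For any $x\ne0$, \eqref{shift} and the absolute continuity of $X_s$ then give
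\[
\P_x(X^*\in E)\le\P_x(g\le s)\to0\qquad(s\downarrow0).
\]
So $X^*$ has a density under every $\P_x$, $x\neq0$. Choose a jointly measurable version and define $u^-$ by \eqref{closest}. Then \eqref{limA} becomes \eqref{uminus}. Substituting \eqref{uminus} twice in \eqref{limB} and using \eqref{span}, we obtain \eqref{WHmin} for a.e.\ $x$.

Finally, fix any $x\ne0$. By \eqref{shift} and the Markov property, for $A\in\mathcal F_s$,
\begin{equation}\label{markov}
\P_x(A,\ s<g,\ X^*\in\dd y)=\frac{c}{\psi(y)}\,\E_x\big[\one_A\one_{\{|y|<\uR_s\}}u^-(X_s,y)\big]\,\dd y .
\end{equation}
Since $X_s$ has a density, we may apply \eqref{WHmin} from the point $X_s$. Together with \eqref{markov} this gives
\begin{equation}\label{markov2}
\int_s^\infty\P_x(A,\ \uR_t<\uR_s,\ \uX_t\in\dd y,\ X_t\in\dd z)\,\dd t=\P_x(A,\ s<g,\ X^*\in\dd y)\,\frac{u^-(z,y)}{2^\alpha c}\,\dd z .
\end{equation}
Take $A$ to be the whole space and let $s\downarrow0$. By \eqref{regular} and monotone convergence, \eqref{WHmin} holds at $x$. \hfill$\square$

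\section{Proofs of Theorems \ref{pocr} and \ref{williams}}\label{proofrest}

\subsection{Proof of Theorem \ref{pocr}}

(i) Put $H(x)=\E_x[|X^*|^{2j}q(X^*)]$. This function is locally bounded, because $|X^*|\le|x|$. For $p\in\cO_l^-$ and $h\in C_c^\infty[0,\infty)$, the relations \eqref{closest}, \eqref{uminus} and \eqref{K} give
\[
\langle H,[p,h]\rangle=c\int|y|^{2j}(I^ah)\frac{qp}\psi\,\dd y=\langle cK_j^-q,[p,h]\rangle .
\]
By \eqref{span}, $H=cK_j^-q$ almost everywhere. Now fix $x\neq0$. We have $X^*=X^*\circ\theta_s$ on $\{s<g\}$, and $g>0$ a.s. Hence
\[
H(x)=\lim_{s\downarrow0}\E_x\big[H(X_s);\,|X_s|\le2|x|\big].
\]
As $X_s$ has a density and $K_j^-q$ is continuous, the limit is $cK_j^-q(x)$. This proves \eqref{moments}.

For $n=0$, the duplication formula turns \eqref{moments} into
\[
\frac{\Gamma(j+1/2)}{\Gamma(1/2)}\,\E_x|X^*|^{2j}=\frac{\Gamma(j+\nu)}{\Gamma(\nu)}\int_\Sp|x\cdot v|^{2j}\eta(\dd v),\qquad j\ge0 .
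\]
These are the Mellin transforms of the two sides of \eqref{intro}.

\smallskip
(ii) Let $b$ be the Beta$(\nu,a)$ density. For $x\in\Sp$, write the law of $(|X^*|^2,X^*/|X^*|)$ under $\P_x$ as $\Lambda(x,\rho,v)\,b(\rho)\dd\rho\,\eta(\dd v)$. Comparison with \eqref{closest} in polar coordinates gives
\[
u^-(x,\sqrt\rho\,v)=\frac{\Gamma(d/2)}{\pi^{d/2}\Gamma(a)}(1-\rho)^{a-1}\Lambda(x,\rho,v).
\]
Let $Y$ be a spherical harmonic of degree $l$, and let $N\geq0$ be an integer. The Funk--Hecke formula \cite{DaiXu} gives
\[
\int_\Sp(x\cdot v)^NY(x)\,\sigma(\dd x)=\frac{\Gamma(d/2)\,N!}{2^N\,(\frac{N-l}2)!\ \Gamma(\frac{N+l+d}2)}\,Y(v)
\]
if $N-l$ is even and non-negative, and zero otherwise. Let $q\in\cO_n^-$ and let $j\geq0$ be an integer. By (i), $\int_\Sp Y(x)\E_x[|X^*|^{2j}q(X^*)]\sigma(\dd x)$ vanishes unless $l=n+2k$ with $0\le k\le j$. In that case it equals
\begin{equation}\label{FH}
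\eta(qY)\,\frac{\Gamma(d/2)\,j!\,\Gamma(n+j+\nu)}{\Gamma(\nu)\,(j-k)!\,\Gamma(n+j+k+d/2)} .
\end{equation}
Rodrigues' formula for the Jacobi polynomials reads
\[
\rho^{n+\nu-1}(1-\rho)^{a-1}J_{n,k}(\rho)=\frac{(-1)^k\Gamma(a)}{\Gamma(a+k)}\,\frac{\dd^k}{\dd\rho^k}\big[\rho^{n+\nu+k-1}(1-\rho)^{a+k-1}\big].
\]
After $k$ integrations by parts, $\eta(qY)\int_0^1\rho^{n+j}J_{n,k}(\rho)b(\rho)\dd\rho$ is seen to equal \eqref{FH} for $j\ge k$, and zero for $j<k$.

The functions $|y|^{2j}q(y)$ span all polynomials, and polynomials determine finite signed measures on the closed unit ball. Hence
\[
\int_\Sp Y(x)\Lambda(x,\rho,v)\,\sigma(\dd x)=\sum_{n+2k=l}\rho^{n/2}J_{n,k}(\rho)\,(\Pi_nY)(v)\qquad\text{for a.e. }(\rho,v).
\]
For a.e.\ $(\rho,v)$, the function $\Lambda(\cdot,\rho,v)$ lies in $L^1(\sigma)$, and we have just found its spherical harmonic coefficients. The series in (ii) is its Poisson integral at the point $\zeta x$. By Fatou's theorem on radial limits, it converges to $\Lambda(x,\rho,v)$ for a.e.\ $x$. \hfill$\square$

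\subsection{Proof of Theorem \ref{williams}}

The law of $\uR_\infty$ has no atoms from any non-zero starting point. So a.s.\ $\uR_\infty\circ\theta_s\ne\uR_s$ for all rational $s$. Together with \eqref{shift}, this shows that the infimum is approached only at time $g$.

Suppose $X$ jumps at $g$. One of $|X_g|$ and $|X_{g-}|$ equals $\uR_\infty$. The first case is excluded by \eqref{regular} and the strong Markov property at jump times. By \eqref{WHmin}, the set $\{t:|X_t|=\uR_t\}$ is a.s.\ Lebesgue-null. The compensation formula then shows that no jump occurs at a time with $|X_{t-}|=\uR_{t-}$, which excludes the second case. Hence $X_{g-}=X_g=X^*$.

The events $\{|y|<\uR_s\}$ and $\{s<T_{|y|}\}$ differ only when $|y|=\uR_s$. So \eqref{pre} follows from \eqref{markov}.

Let $\mathcal G$ be generated by $X^*$ and the events $A\cap\{s<g\}$, where $s>0$ and $A\in\mathcal F_s$. The path $(X_t,\,t<g)$ is $\mathcal G$-measurable. For $s<t$,
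\[
\{s<g\le t\}=\{\uR_t<\uR_s\}\cap\{\uR_\infty\circ\theta_t\ge\uR_t\},
\]
and $X^*=\uX_t$ on this event. Write $N_y(\Psi)$ for the right side of \eqref{post}. The Markov property at time $t$ and \eqref{markov2} give, for measurable $\phi\ge0$,
\[
\E_x\Big[\one_{A\cap\{s<g\}}\phi(X^*)\int_g^\infty\Psi\circ\theta_t\,\dd t\Big]=\E_x\big[\one_{A\cap\{s<g\}}\phi(X^*)N_{X^*}(\Psi)\big].
\]
The events $A\cap\{s<g\}\cap\{X^*\in E\}$ form a $\pi$-system, and $g>0$ a.s. Hence
\begin{equation}\label{condG}
\E_x\Big[\int_g^\infty\Psi\circ\theta_t\,\dd t\ \Big|\ \mathcal G\Big]=N_{X^*}(\Psi).
\end{equation}
This holds first for bounded $\Psi$ which vanish when $|X_0|$ is large, and then for all $\Psi\ge0$ by monotone convergence. In particular \eqref{post} holds.

Now let $\Xi=\prod_{i=1}^m\Xi_i$, where $\Xi_i=\int_0^\infty\e^{-\lambda_it}F_i(X_t)\dd t$ with $\lambda_i>0$ and $F_i\in C_c(\R^d)$. The function $t\mapsto\Xi\circ\theta_t$ is absolutely continuous and vanishes for large $t$. Differentiating it gives
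\[
\Xi\circ\theta_g=\int_g^\infty\Psi\circ\theta_t\,\dd t,\qquad \Psi=\sum_i\big(F_i(X_0)-\lambda_i\Xi_i\big)\prod_{k\ne i}\Xi_k .
\]
Moreover $\E_x\int_0^\infty|\Psi|\circ\theta_t\,\dd t\le C\sum_iG|F_i|(x)<\infty$. By \eqref{condG}, $\E_x[\Xi\circ\theta_g\mid\mathcal G]=N_{X^*}(\Psi)$, which is a function of $X^*$ alone. The functionals $\Xi$ are closed under multiplication and generate the $\sigma$-field of path space. The monotone class theorem gives the conditional independence. It also shows that \eqref{post} determines the conditional law of $(X_{g+t},\,t\ge0)$. \hfill$\square$

\section{Isotropic stable processes and ellipsoids}\label{iso}

Let $\psi(\xi)=|\xi|^\alpha$. Then $\cO_n^+=\cO_n^-$ is the space of harmonic polynomials in $\cP_n$, and $[q,f]=qf$. For such $q$ and $|x|<R$, Poisson's formula gives
\[
\int_\Sp\frac{q(Rv)}{|x-Rv|^d}\,\sigma(\dd v)=\frac{R^{2-d}q(x)}{R^2-|x|^2}.
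\]
It follows that \eqref{uminus} and \eqref{uplus} are solved, on their respective domains, by
\[
u^\pm(x,y)=\frac{\Gamma(d/2)}{\pi^{d/2}\Gamma(a)}\,\frac{\big||x|^2-|y|^2\big|^a}{|x-y|^d}.
\]
Thus \eqref{closest} becomes
\[
\P_x(X^*\in\dd y)=\frac{\Gamma(d/2)^2}{\pi^{d/2}\Gamma(\nu)\Gamma(a)}\,\frac{(|x|^2-|y|^2)^a}{|x-y|^d\,|y|^\alpha}\,\dd y,\qquad |y|<|x|,
\]
which is Theorem 1.1 of \cite{Deep3}. In the same way, Theorem \ref{passage} reduces to the formulas of \cite{Riesz,BGR}.

Now let $X'$ be isotropic and let $L$ be an invertible matrix. The process $X=LX'$ satisfies Assumption \ref{ass}, with $\psi(\xi)=|L^{\mathsf T}\xi|^\alpha$. Our theorems for $X$ give the entrance and exit laws of $X'$ for the ellipsoids $\{x:|Lx|<r\}$, and its point of closest reach in the norm $|Lx|$. In particular, measured in that norm, the overshoot on leaving an ellipsoid has the same law as for a ball.

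\section{Planar Cauchy processes}\label{cauchy}

Let $d=2$ and $\alpha=1$. Then $\nu=1/2$, and the gamma variables in \eqref{intro} cancel. For every symmetric planar Cauchy process, $\inf_t|X_t|$ therefore has the law of $|x\cdot U|$. Equivalently,
\[
\P_x(T_r<\infty)=\int_\Sp\one_{\{|x\cdot v|<r\}}\frac{\sigma(\dd v)}{\psi(v)}\Bigg/\int_\Sp\frac{\sigma(\dd v)}{\psi(v)} .
\]
So the process hits a disc with the same probability as a random straight line through its starting point, whose normal has law $\eta$.

For two independent standard Cauchy processes we have $\psi(\xi)=|\xi_1|+|\xi_2|$, and the L\'evy measure is carried by the coordinate axes. Take $x=(1,0)$ and $r=\sin\beta$ with $0<\beta<\pi/2$. Then
\[
\P_x(T_r<\infty)=\frac{\int_0^\beta(\cos w+\sin w)^{-1}\dd w}{\int_0^{\pi/2}(\cos w+\sin w)^{-1}\dd w}=\frac12+\frac{\log\tan(\beta/2+\pi/8)}{2\log(1+\sqrt2)} .
\]
The isotropic value is $2\beta/\pi$. For both processes the symmetries of $\eta$ and \eqref{mean} give $\E_x[X^*]=x/2$.

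\end{document}
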